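\documentclass[a4paper,twoside,reqno]{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage[all]{xy}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\vtimes}{\mathbin{\overline{\otimes}}}

\title{Exact semiprojective $C^*$-algebras are nuclear}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a separable weakly semiprojective $C^*$-algebra is nuclear unless the identity map of $C^*(\F_\infty)$ factors approximately through matrix algebras over it.
In particular, every exact semiprojective $C^*$-algebra is nuclear, and the minimal tensor product of two non-nuclear $C^*$-algebras is never semiprojective.
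\end{abstract}

\maketitle

\section{Introduction}

Semiprojective $C^*$-algebras are the building blocks of Blackadar's non-commutative shape theory (\cite{Bla85}), and they lie behind many of the perturbation arguments used in the subject (\cite{Lor97}).
Two problems have accompanied the notion from the start.
One is to determine which $C^*$-algebras are semiprojective, and in particular which simple ones are (\cite{Bla04}).
The other is Blackadar's question whether every separable $C^*$-algebra is an inductive limit of semiprojective ones.

Work on the first problem has produced permanence results, such as the one for subalgebras of finite codimension in \cite{End14}.
It has also produced complete answers for commutative $C^*$-algebras (\cite{ST12}), for subhomogeneous $C^*$-algebras (\cite{End16}) and for Kirchberg algebras satisfying the UCT (\cite{End15}).
All three classes consist of nuclear $C^*$-algebras.
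The familiar non-nuclear examples, such as the full group $C^*$-algebra $C^*(\F_2)$, are not even exact.

Between these extremes lie the exact non-nuclear $C^*$-algebras, among them many reduced group $C^*$-algebras, reduced crossed products and reduced free products.
Here the known obstructions depend on special features of the algebra at hand.
For instance, $C^*_r(\F_2)$ is not semiprojective because it has no finite-dimensional representations but, by a theorem of Haagerup and Thorbj{\o}rnsen (\cite{HT05}), has approximate ones.
See the questions at the end of \cite{ESS20}.

In this paper we show that there are no semiprojective $C^*$-algebras in this range.
If a weakly semiprojective $C^*$-algebra is not nuclear, then the identity of $C^*(\F_\infty)$ factors approximately through matrix algebras over it by completely positive contractions (Theorem \ref{main}).
The same dichotomy holds for its ideals, its hereditary subalgebras and its subalgebras with conditional expectation.
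For all these algebras, nuclearity, exactness, local reflexivity and the weak expectation property are therefore equivalent (Corollary \ref{exact}).
It also follows that a minimal tensor product of two non-nuclear algebras is never semiprojective (Corollary \ref{tensor}), and that the description of the simple semiprojective algebras extends from the nuclear to the exact setting (Corollary \ref{simple}).
We do not settle Blackadar's question, but we show that exact building blocks can only produce nuclear limits (Corollary \ref{limits}).

The proof starts from Haagerup's characterization of injectivity in \cite{Haa85}, which we use to correlate a non-nuclear $C^*$-algebra with the regular representation of a free group.
The representations of Pytlik and Szwarc (\cite{PS86}) then turn this correlation into a homotopy, to which the lifting technique of \cite{Bla16}, \cite{CS23} and \cite{Shu25} applies.
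This carries the correlation over to the full group $C^*$-algebra, where it can be amplified by averaging.

\section{Non-nuclear $C^*$-algebras and free groups}\label{sec preliminaries}

In this section we relate an arbitrary non-nuclear $C^*$-algebra to the regular representation of a free group (Proposition \ref{correlation}).
Semiprojectivity plays no role yet.

We abbreviate completely positive and contractive by ccp.
The symbols $\otimes$ and $\vtimes$ stand for the minimal and the von Neumann tensor product, and $A^+$ is $A$ with a new unit adjoined.
For a discrete group $\Gamma$ we write $u_g$ for the canonical unitaries of the full group $C^*$-algebra $C^*(\Gamma)$.
The regular representations are given by $\lambda_g\delta_x=\delta_{gx}$ and $\rho_g\delta_x=\delta_{xg^{-1}}$, and $L(\Gamma)=\lambda(\Gamma)''=\rho(\Gamma)'$.
The free group $\F_n$ has generators $g_1,\dots,g_n$ and word length $|\cdot|$, and we put $u_i=u_{g_i}$.
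On a direct product of free groups, $|\cdot|$ is the sum of the word lengths.

\begin{definition}\label{def factor}
For $C^*$-algebras $A$ and $B$ we write $B\prec A$ if the identity of $B$ is a point-norm limit of compositions of ccp maps $B\rightarrow M_k(A)\rightarrow B$, where $k$ may vary.
\end{definition}

This relation is transitive and compatible with minimal tensor products, and $B$ is nuclear if and only if $B\prec\mathbb{C}$.
We have $B\prec A$ if $B$ is a matrix algebra over $A$, a hereditary subalgebra of $A$, or the range of a conditional expectation on $A$.
Using a slice map one also finds $B\prec B\otimes C$ for $C\neq 0$.

The following criterion is how we will recognize the relation $C^*(\F_\infty)\prec B$.
Note that it places no bound on the norms of the elements $z_j$.

\begin{lemma}\label{criterion}
Let $B$ be a $C^*$-algebra. Suppose that for all $m\in\mathbb{N}$ and $\eta\in(0,1)$ there are $k\in\mathbb{N}$, elements $z_1,\dots,z_m\in M_k(B)$ and a ccp map $\psi\colon M_k(B)\rightarrow C^*(\F_m)$ with
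\[\|\psi(z_j)-u_j\|\leq\eta,\qquad\|\psi(z_j^*z_j)\|\leq 1+\eta,\qquad\|\psi(z_jz_j^*)\|\leq 1+\eta.\]
Then $C^*(\F_\infty)\prec B$.
\end{lemma}

\begin{proof}
We first replace the $z_j$ by contractions.
Represent $C^*(\F_m)$ faithfully and unitally, and let $\psi=V^*\pi(\cdot)V$ be a Stinespring dilation with $\|V\|\leq 1$. Then
\[(\pi(z_j)V-Vu_j)^*(\pi(z_j)V-Vu_j)\leq(1+\eta)-2(1-\eta)+1=3\eta,\]
and likewise $\|\pi(z_j^*)V-Vu_j^*\|^2\leq 3\eta$. Hence
\[X=\begin{pmatrix}0&\pi(z_j)\\ \pi(z_j^*)&0\end{pmatrix}\quad\text{and}\quad Y=\begin{pmatrix}Vu_j\\ V\end{pmatrix}\]
satisfy $\|(X-1)Y\|\leq\sqrt{6\eta}$.
Let $f(s)=\max(-1,\min(s,1))$. Since $|f(s)-1|\leq|s-1|$, we also have $\|(f(X)-1)Y\|\leq\sqrt{6\eta}$.
As $f$ is odd, $f(X)$ has the same form as $X$ with a contraction $b_j\in M_k(B)$ in place of $z_j$.
Thus $\|\pi(b_j)V-Vu_j\|\leq\sqrt{6\eta}$ and
\[\|\psi(b_j)-u_j\|\leq\sqrt{6\eta}+\sqrt{3\eta}+\eta\leq 6\sqrt{\eta}.\]

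Each $b_j$ is the upper left corner of a unitary in $M_2(M_k(B)^+)$, so there is a unital ccp map $C^*(\F_m)\rightarrow M_k(B)^+$ sending $u_j$ to $b_j$.
Cutting it down by a suitable member of an approximate unit gives a ccp map $\alpha\colon C^*(\F_m)\rightarrow M_k(B)$ with $\|\psi\alpha(u_j)-u_j\|\leq\varepsilon:=7\sqrt{\eta}$.

Write $\psi\alpha=W^*\sigma(\cdot)W$ with a unital representation $\sigma$ and a contraction $W$.
As above, $\|\sigma(u_j)W-Wu_j\|^2\leq 2\varepsilon$.
This gives $\|\sigma(u_g)W-Wu_g\|\leq|g|\sqrt{2\varepsilon}$ and therefore
\[\|\psi\alpha(u_g)-W^*Wu_g\|\leq|g|\sqrt{2\varepsilon}\qquad(g\in\F_m).\]
Taking $g=g_1$ shows $\|W^*W-1\|\leq\varepsilon+\sqrt{2\varepsilon}$.
So $\psi\alpha$ tends pointwise to the identity as $\eta\rightarrow 0$, and $C^*(\F_m)\prec B$.
The claim follows because the algebras $C^*(\F_m)$ are retracts of $C^*(\F_\infty)$ with dense union.
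\end{proof}

The representations $\pi_t$ in the next lemma are those of Pytlik and Szwarc (\cite{PS86}).
What we need in addition is that Fell's absorption principle for them is implemented by a {\itshape norm}-continuous path of unitaries.

\begin{lemma}\label{deformation}
Let $\Gamma$ be a finite direct product of groups $\F_n$ with $1\leq n<\infty$, and let $H=\ell^2(\Gamma)$.
For $t\in[0,1)$ there is a unitary representation $\pi_t$ of $\Gamma$ on $H$ with $\langle\pi_t(g)\delta_e,\delta_e\rangle=t^{|g|}$.
Moreover, there is a norm-continuous path $(W_t)_{t\in[0,1)}$ of unitaries on $H\otimes H$ such that the maps $\Theta_t(x)=W_t(x\otimes 1)W_t^*$ have the following properties:
\begin{enumerate}
\item $\Theta_t(L(\Gamma))\subseteq L(\Gamma)\vtimes\B(H)$,
\item $\Theta_0(x)=1\otimes x$ for $x\in L(\Gamma)$,
\item the compression of $\Theta_t(\lambda_g)$ to $H\otimes\delta_e$ is $t^{|g|}\lambda_g$.
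\end{enumerate}
\end{lemma}

\begin{proof}
By taking tensor products it suffices to treat $\Gamma=\F_n$.
Let $S$ be the unilateral shift on sequences indexed by $\mathbb{N}_0$, let $p=1-SS^*$, and put
\[T=1-p+\sqrt{1-t^2}\,p,\qquad U=T^{-1}(1-tS^*)^{-1}(1-tS).\]
The operator $U$ is bounded and invertible both on $\ell^1(\mathbb{N}_0)$ and on $\ell^2(\mathbb{N}_0)$.
It is unitary on the latter space because
\[(1-tS)(1-tS^*)=1-t(S+S^*)+t^2(1-p)=(1-tS^*)T^2(1-tS).\]
It depends norm-continuously on $t$ and equals $1$ for $t=0$.

Fix an end of the Cayley tree of $\Gamma$, on which $\Gamma$ acts from the left.
For $x\in\Gamma$ identify the geodesic ray from $x$ to this end with $\mathbb{N}_0$.
Let $U_x$ act as $U$ on the functions supported on this ray, and as the identity on those supported off it.

We now work on $\ell^1(\Gamma)$.
Let $R$ be the contraction which moves each $\delta_y$ one step towards the end.
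Let $P_x$ be the contraction which moves each $\delta_y$ one step towards $x$, with $P_x\delta_x=0$.
Let $T_x$ multiply $\delta_x$ by $\sqrt{1-t^2}$ and fix all other $\delta_y$.
The operators $D_x=(1-tP_x)T_x$ are invertible and satisfy $D_{gx}=\lambda_gD_x\lambda_g^{-1}$.
On the ray of $x$ we have $R=S$ and $P_x=S^*$, while $R\delta_y=P_x\delta_y$ for $y$ off this ray.
Hence $D_xU_x=1-tR$ for every $x$, and so
\[U_xU_y^*=D_x^{-1}D_y\quad\text{on }\ell^1(\Gamma).\]

The unitaries $\pi_t(g)=U_eU_g^*\lambda_g$ therefore agree with $D_e^{-1}\lambda_gD_e$ on $\ell^1(\Gamma)$, so they form a representation.
We have $\pi_0=\lambda$, and
\[\pi_t(g)\delta_e=\sqrt{1-t^2}\;T_e^{-1}\sum_{j=0}^{|g|}t^jP_e^j\delta_g\]
has coefficient $t^{|g|}$ at $\delta_e$.

With matrix units $e_{xy}$ for $\B(H)$, define the unitaries
\[W_t'=\sum_x e_{xx}\otimes\lambda_xU_{x^{-1}},\qquad Z=\sum_x\lambda_x\otimes e_{xx}.\]
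The path $W_t'$ is norm-continuous since all $U_x$ are copies of $U\oplus 1$.
On $\ell^1(\Gamma)$ we compute
\[\lambda_{gy}U_{(gy)^{-1}}U_{y^{-1}}^*\lambda_y^*=D_e^{-1}\lambda_{gy}\lambda_y^*D_e=\pi_t(g),\]
which means that $W_t'(\lambda_g\otimes 1)W_t'^*=\lambda_g\otimes\pi_t(g)$.
Finally, $Z$ belongs to $L(\Gamma)\vtimes\B(H)$, fixes $H\otimes\delta_e$ pointwise and satisfies $Z(1\otimes\lambda_g)Z^*=\lambda_g\otimes\lambda_g$.
So $W_t=Z^*W_t'$ has the required properties.
\end{proof}

Let us call a unitary representation of $\Gamma$ {\itshape of regular type} if it is contained in a multiple of $\rho$.
By polar decomposition, a representation is of regular type as soon as its space is densely spanned by the ranges of bounded intertwiners coming from representations of regular type.

\begin{definition}\label{def regular}
Let $B$ be a $C^*$-algebra. A regular coefficient on $B\times\Gamma$ is a function of the form
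\[\omega(b,g)=\langle\varphi(b)v_g\xi,\xi\rangle,\]
where $v$ is a representation of $\Gamma$ of regular type, $\varphi\colon B\rightarrow v(\Gamma)'$ is ccp and $\|\xi\|\leq 1$.
\end{definition}

To produce such functions we use the following result of Haagerup, in which the bar refers to the complex conjugate algebra.

\begin{lemma}[Lemma 2.2 in \cite{Haa85}]\label{Haagerup}
If a finite von Neumann algebra $M$ is not injective, then there are a non-zero central projection $p$ and unitaries $w_1,\dots,w_r$ of $pM$ with $\|\sum_i w_i\otimes\overline{w_i}\|<r$.
\end{lemma}

Our $C^*$-algebras need not have traces, so we first have to reach a finite von Neumann algebra.

\begin{lemma}\label{finite}
Let $B$ be a separable non-nuclear $C^*$-algebra. Then there is a von Neumann algebra $M$ with a faithful normal tracial state such that:
\begin{enumerate}
\item there are unitaries $w_1,\dots,w_r\in M$ with $\|\sum_i w_i\otimes\overline{w_i}\|<r$,
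\item every tuple $(y_1,\dots,y_n)$ of contractions in $M$ is an ultraweak limit of tuples $(\beta(b_1),\dots,\beta(b_n))$, where $k\in\mathbb{N}$, the map $\beta\colon M_k(B)\rightarrow M$ is ccp and the $b_i$ are contractions.
\end{enumerate}
\end{lemma}

\begin{proof}
The bidual of $B$ is not injective (see \cite[Chapter 9]{BO08}).
It is a product of algebras generated by cyclic representations, so $P=\pi(B)''$ is not injective for some cyclic representation $\pi$.
Let $Q=P\rtimes\mathbb{R}$ be the crossed product by a modular group, with implementing unitaries $\ell_s$.
By \cite{Tak73}, $Q$ is semifinite and its dual crossed product is $P\vtimes\B(L^2(\mathbb{R}))$.
Injectivity passes to corners, to increasing unions and to crossed products by $\mathbb{R}$ (\cite[Section 6]{Con76}).
Hence $Q$ is not injective, and neither is $eQe$ for some projection $e$ of finite trace.
After making $e$ smaller according to Lemma \ref{Haagerup}, the algebra $M=eQe$ satisfies (1).

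It suffices to prove (2) for $Q$ in place of $M$, since we can then compress by $e$.
Let $C$ be the $C^*$-algebraic crossed product of $P$ by the discrete group $\mathbb{Q}$.
The canonical map $\iota\colon C\rightarrow Q$ has ultraweakly dense range, so by Kaplansky's theorem we may assume that $y_i=\iota(c_i)$ for contractions $c_i\in C$.
For a finite set $E\subseteq\mathbb{Q}$ let $\alpha_E\colon C\rightarrow M_E(P)$ be the compression of the regular representation, and let
\[\beta_E\colon M_E(P)\rightarrow Q,\qquad(x_{st})\mapsto\frac{1}{|E|}\sum_{s,t\in E}\ell_sx_{st}\ell_t^*.\]
Both maps are ccp, and $\beta_E\alpha_E\rightarrow\iota$ pointwise in norm along a F{\o}lner sequence (\cite[Section 4.2]{BO08}).
Since $\beta_E$ is normal, a second application of Kaplansky's theorem allows us to replace the contractions $\alpha_E(c_i)$ by images of contractions in $M_E(B)$.
\end{proof}

We come to the main result of this section.
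The correlation $c$ which it provides may be very small, but it is large compared with $N^{-1/2}$.
Tensoring with $\pi_c$ plays a role here similar to that of percolation in the work of Gaboriau and Lyons (\cite{GL09}).

\begin{proposition}\label{correlation}
Let $B$ be a separable non-nuclear $C^*$-algebra, and let $m\in\mathbb{N}$ and $K>0$.
Then there are $N\in\mathbb{N}$ and $c\in(0,1)$ with $c^2N\geq K$ such that the following holds for $n=mN$.
For every $\varepsilon>0$ there are $k\in\mathbb{N}$, contractions $b_1,\dots,b_n\in M_k(B)$ and a regular coefficient $\omega$ on $M_k(B)\times\F_n$ with $|\omega(b_i,g_i)-c|<\varepsilon$ for all $i$ and
\[|\omega(b_i^*b_j,g_i^{-1}g_j)-c^2|<\varepsilon,\qquad|\omega(b_ib_j^*,g_ig_j^{-1})-c^2|<\varepsilon\qquad(i\neq j).\]
\end{proposition}

\begin{proof}
Take $(M,\tau)$ and $w_1,\dots,w_r$ from Lemma \ref{finite}.
Then $r\geq 2$ and $\|\sum_i w_i\otimes\overline{w_i}\|\leq\theta r$ for some $\theta\in(0,1)$.
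For $l\in\mathbb{N}$ put $N=r^l$ and $n=mN$.
Let $y_1,\dots,y_n$ be the list of the $N$ products $w_{i_1}\cdots w_{i_l}$, repeated $m$ times, so that
\[\Big\|\sum_{i=1}^n y_i\otimes\overline{y_i}\Big\|\leq\theta^ln.\]
Define $c>0$ by $c^2=\min\{\frac12,(4\theta^ln)^{-1}\}$.
Then $c^2N=\min\{\frac12r^l,(4\theta^lm)^{-1}\}$, and we fix $l$ so large that this is at least $K$.

Let $g\mapsto y_g$ be the homomorphism on $\F_n$ sending $g_i$ to $y_i$, and let $J$ be the canonical conjugation of $L^2(M,\tau)$.
On $L^2(M,\tau)\otimes\ell^2(\F_n)$ consider
\[v_g=Jy_gJ\otimes\pi_c(g),\qquad\xi=\widehat{1}\otimes\delta_e,\]
so that $\langle v_g\xi,\xi\rangle=\tau(y_g^*)c^{|g|}$.
Put $h=\sum_i(y_i\otimes\overline{y_i}+y_i^*\otimes\overline{y_i^*})$.
In the expansion of $(\tau\otimes\overline{\tau})(h^d)$ every word contributes a non-negative term.
Keeping only the reduced words gives
\[c^{2d}\sum_{|g|=d}|\tau(y_g)|^2\leq c^{2d}\|h\|^d\leq(2\theta^lnc^2)^d\leq 2^{-d}.\]
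The positive definite function $\langle v_g\xi,\xi\rangle$ is thus square-summable.
By Godement's theorem (\cite[13.8.6]{Dix77}), the subrepresentation generated by $\xi$ is contained in the regular representation.
Since $M\otimes 1$ commutes with $v$, the restriction of $v$ to the closed span of $(M\otimes 1)v(\F_n)\xi$ is of regular type.
Consequently
\[\omega(b,g)=\tau(\beta(b)y_g^*)\,c^{|g|}\]
is a regular coefficient for every ccp map $\beta\colon M_k(B)\rightarrow M$.

Now let $k$, $\beta$ and the contractions $b_i$ run through a net with $\beta(b_i)\rightarrow y_i$ ultraweakly, as in Lemma \ref{finite}.
Write $\beta=V^*\sigma(\cdot)V$ with $\|V\|\leq 1$. For $\zeta,\zeta'\in L^2(M,\tau)$ we have
\[\|\sigma(b_j)V\zeta-Vy_j\zeta\|^2\leq 2\|\zeta\|^2-2\operatorname{Re}\langle\beta(b_j)\zeta,y_j\zeta\rangle\rightarrow 0\]
and therefore
\[\lim\langle\beta(b_i^*b_j)\zeta,\zeta'\rangle=\lim\langle y_j\zeta,\beta(b_i)\zeta'\rangle=\langle y_i^*y_j\zeta,\zeta'\rangle.\]
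The same argument applied to the adjoints gives $\beta(b_ib_j^*)\rightarrow y_iy_j^*$.
Hence the three values of $\omega$ in the statement converge to $c$, $c^2$ and $c^2$.
\end{proof}

\section{A dichotomy for semiprojective $C^*$-algebras}\label{section main}

We now bring in the lifting hypothesis. We recall the definitions first and refer to \cite{Lor97} for background.

\begin{definition}[\cite{Bla85}, \cite{Lor97}]\label{def sp}
A separable $C^*$-algebra $A$ is semiprojective if, for every increasing sequence of ideals $J_n$ in a $C^*$-algebra $D$, every $^*$-homomorphism $A\rightarrow D/\overline{\bigcup_nJ_n}$ lifts to a $^*$-homomorphism $A\rightarrow D/J_n$ for some $n$.
It is weakly semiprojective if, for every sequence of $C^*$-algebras $D_n$, every $^*$-homomorphism $A\rightarrow\prod_nD_n/\bigoplus_nD_n$ lifts to a $^*$-homomorphism $A\rightarrow\prod_nD_n$.
\end{definition}

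Semiprojectivity implies weak semiprojectivity, and we only use the weaker notion.
If $A$ is weakly semiprojective then so is $M_k(A^+)$.
Indeed, one first lifts the matrix units and then lifts the copy of $A$ inside the corners given by the lift of $e_{11}$.

The plan for Theorem \ref{main} is as follows.
Proposition \ref{correlation} gives many elements $b_i$, each weakly correlated with its own free generator.
We would like to identify $N$ of these generators with each other and to average the corresponding elements, so that the correlations add up while the errors do not.
Generators can be identified in $C^*(\F_n)$ but not in $L(\F_n)$, so we are led to the approximate lifting problem
\[\begin{xy}\xymatrix{
& C^*(\F_n)\otimes\B(\mathcal{K}) \ar[d]^{\lambda\otimes\id}\\
A \ar[r]^(0.3){\pi} \ar@{-->}[ur] & L(\F_n)\vtimes\B(\mathcal{K})
}\end{xy}\]
where $\mathcal{K}$ is a Hilbert space.
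Weak semiprojectivity does not apply to such a problem directly.
However, Lemma \ref{deformation} shows that after an arbitrarily small change of its coefficients, $\pi$ is homotopic to a map into $1\otimes\B(\mathcal{K}')$, and such a map trivially lifts.

The next lemma transports a lift along this homotopy.
It follows from Shulman's homotopy lifting theorem in \cite{Shu25}, see also \cite{Bla16} and \cite{CS23}. We include a short proof.

\begin{lemma}\label{homotopy}
Let $A$ be weakly semiprojective, $q\colon D\rightarrow C$ a surjective $^*$-homomorphism and $(\varphi_s)_{s\in[0,1]}$ a point-norm continuous path of $^*$-homomorphisms $A\rightarrow C$.
If $\varphi_0$ lifts to a $^*$-homomorphism $\psi\colon A\rightarrow D$, then there are $^*$-homomorphisms $\psi_n\colon A\rightarrow D$ with $q\circ\psi_n\rightarrow\varphi_1$ pointwise in norm.
\end{lemma}

\begin{proof}
After passing to subalgebras we may assume that $C$ and $D$ are separable.
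Let $(e_n)$ be an approximate unit for $I=\ker(q)$ which is quasicentral in $D$.
The class $h$ of $(1-e_n)$ in $\ell^\infty(D^+)/c_0(D^+)$ commutes with $D$ and annihilates $I$.
So $f\otimes d\mapsto f(h)d$ defines a $^*$-homomorphism
\[\gamma\colon\mathcal{C}([0,1],D)\rightarrow\ell^\infty(D)/c_0(D)\]
which vanishes on $\mathcal{C}_0((0,1],I)$. It therefore factors through
\[\mathcal{C}([0,1],D)/\mathcal{C}_0((0,1],I)\cong\{(d,f)\in D\oplus\mathcal{C}([0,1],C):q(d)=f(0)\}.\]
Composing with $a\mapsto(\psi(a),s\mapsto\varphi_s(a))$ gives a $^*$-homomorphism $A\rightarrow\ell^\infty(D)/c_0(D)$, which lifts to a sequence $(\psi_n)$.
The map induced by $q$ sends $h$ to $1$, so it sends the class of $(\psi_n(a))$ to the class of the constant sequence $\varphi_1(a)$.
\end{proof}

We can now realize regular coefficients in the full group $C^*$-algebra.
The use of finite quotients in the last step goes back to Wassermann (\cite{Was76}).

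\begin{proposition}\label{lifting}
Let $A$ be weakly semiprojective and $B\prec A$.
Let $\Gamma$ be as in Lemma \ref{deformation} and let $\omega$ be a regular coefficient on $B\times\Gamma$.
Then for every finite set $\mathcal{F}\subseteq B\times\Gamma$ and every $\varepsilon>0$ there are a finite quotient $\Gamma\rightarrow G$, $g\mapsto\bar{g}$, and a ccp map $\psi\colon B\otimes C^*(G)\rightarrow C^*(\Gamma)$ with
\[\|\psi(b\otimes u_{\bar{g}})-\omega(b,g)u_g\|<\varepsilon\qquad\text{for all }(b,g)\in\mathcal{F}.\]
\end{proposition}

\begin{proof}
We are free to change $\omega$ by arbitrarily small amounts on $\mathcal{F}$, and we will do so several times.

{\itshape Step 1: Reductions.}
Choose ccp maps $\alpha\colon B\rightarrow M_k(A^+)$ and $\beta\colon M_k(A^+)\rightarrow B$ whose composition is close to the identity on the elements occurring in $\mathcal{F}$.
The function $(x,g)\mapsto\omega(\beta(x),g)$ is again a regular coefficient, and a solution for it can be composed with $\alpha\otimes\id$.
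So we may assume that $B=A$ and that $A$ is unital.

Let $\varphi$, $v$ and $\xi$ be as in Definition \ref{def regular}, and let $\varphi=V^*\pi(\cdot)V$ be the minimal Stinespring dilation.
The formula $v_g'\pi(a)V\zeta=\pi(a)Vv_g\zeta$ defines a unitary representation which commutes with $\pi$ and satisfies $\omega(a,g)=\langle\pi(a)v_g'V\xi,V\xi\rangle$.
It is of regular type since the operators $\pi(a)V$ are intertwiners.
We restrict to the separable invariant subspace generated by $V\xi$, embed it into a multiple of $\rho$ and extend $\pi$ by zero.
With $H=\ell^2(\Gamma)$ and a separable Hilbert space $\mathcal{K}$ we may thus assume that
\[\omega(a,g)=\langle\pi(a)(\rho_g\otimes 1)\xi,\xi\rangle\]
for a $^*$-homomorphism $\pi\colon A\rightarrow L(\Gamma)\vtimes\B(\mathcal{K})$ and a vector $\xi\in H\otimes\mathcal{K}$ with $\|\xi\|\leq 1$.
After a small change, $\xi=\sum_{x\in E}\delta_x\otimes\xi_x$ for a finite set $E\subseteq\Gamma$.
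In terms of the Fourier series $\pi(a)\sim\sum_h\lambda_h\otimes\pi(a)_h$ this reads
\[\omega(a,g)=\sum_{x,y\in E}\langle\pi(a)_{ygx^{-1}}\xi_x,\xi_y\rangle.\]

{\itshape Step 2: Lifting to the full group $C^*$-algebra.}
Put $\mathcal{K}'=H\otimes\mathcal{K}$, $\xi_x'=\delta_e\otimes\xi_x$ and $\xi'=\sum_{x\in E}\delta_x\otimes\xi_x'$.
By Lemma \ref{deformation}, the $^*$-homomorphisms
\[\varphi_t=(\Theta_t\otimes\id)\circ\pi\colon A\rightarrow L(\Gamma)\vtimes\B(\mathcal{K}'),\qquad t\in[0,1),\]
form a norm-continuous path with $\varphi_0(a)=1\otimes\pi(a)\in 1\otimes\B(\mathcal{K}')$.
Part (3) of that lemma and the normality of $\Theta_t$ give
\[\langle\varphi_t(a)(\rho_g\otimes 1)\xi',\xi'\rangle=\sum_{x,y\in E}t^{|ygx^{-1}|}\langle\pi(a)_{ygx^{-1}}\xi_x,\xi_y\rangle.\]
Fix $t<1$ so close to $1$ that this is close to $\omega(a,g)$ on $\mathcal{F}$.

Let $D$ be the $C^*$-algebra of those bounded sequences $(d_j)$ in $C^*(\Gamma)\otimes\B(\mathcal{K}')$ for which $(\lambda\otimes\id)(d_j)$ converges $^*$-strongly.
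Taking the limit defines a $^*$-homomorphism $q\colon D\rightarrow L(\Gamma)\vtimes\B(\mathcal{K}')$.
It is surjective by Kaplansky's theorem, as $H\otimes\mathcal{K}'$ is separable.
The map $\varphi_0$ lifts to $D$ by constant sequences.
Lemma \ref{homotopy} therefore provides a $^*$-homomorphism $A\rightarrow D$ whose composition with $q$ is close to $\varphi_t$ on the elements occurring in $\mathcal{F}$.
Evaluating it at a large index $j$, we obtain a $^*$-homomorphism $\Psi\colon A\rightarrow C^*(\Gamma)\otimes\B(\mathcal{K}')$.
After one more small change we may assume that
\begin{equation}\label{coefficient}
\omega(a,g)=\big\langle(\lambda\otimes\id)(\Psi(a))(\rho_g\otimes 1)\xi',\xi'\big\rangle.\tag{$\ast$}
\end{equation}

{\itshape Step 3: Passing to a finite quotient.}
For each $(a,g)\in\mathcal{F}$ choose a finite sum $z_a=\sum_hu_h\otimes z_{a,h}$ with $\|\Psi(a)-z_a\|<\varepsilon/2$.
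Since $\Gamma$ is residually finite, there is a finite quotient $G$ such that the quotient map is injective on the finite set consisting of $E$ and all elements $hxg^{-1}$ with $x\in E$, $(a,g)\in\mathcal{F}$ and $z_{a,h}\neq 0$.

Let $\lambda^G$ and $\rho^G$ be the regular representations of $G$, and define a $^*$-homomorphism $\kappa\colon C^*(\Gamma)\rightarrow C^*(\Gamma)\otimes\B(\ell^2(G))$ by $\kappa(u_h)=u_h\otimes\lambda^G_{\bar{h}}$.
As $\lambda^G$ and $\rho^G$ commute and $C^*(G)$ is finite-dimensional,
\[\Pi(a\otimes u_{\bar{g}})=(\kappa\otimes\id)(\Psi(a))\,(1\otimes\rho^G_{\bar{g}}\otimes 1)\]
defines a $^*$-homomorphism $\Pi\colon A\otimes C^*(G)\rightarrow C^*(\Gamma)\otimes\B(\ell^2(G)\otimes\mathcal{K}')$.
Represent $C^*(\Gamma)$ faithfully and let
\[Y\zeta=\sum_{x\in E}u_x\zeta\otimes\delta_{\bar{x}}\otimes\xi_x'.\]
This is a contraction because the elements $\bar{x}$, $x\in E$, are distinct.
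So $\psi=Y^*\Pi(\cdot)Y$ is a ccp map with values in $C^*(\Gamma)$.

For $(a,g)\in\mathcal{F}$ we have
\[Y^*(\kappa\otimes\id)(z_a)(1\otimes\rho^G_{\bar{g}}\otimes 1)Y=\sum\langle z_{a,h}\xi_x',\xi_y'\rangle\,u_{y^{-1}hx},\]
where the sum runs over all $h\in\Gamma$ and $x,y\in E$ for which $hxg^{-1}$ and $y$ have the same image in $G$.
By the choice of $G$, every non-zero term has $hxg^{-1}=y$, that is $y^{-1}hx=g$. Hence the sum equals
\[\big\langle(\lambda\otimes\id)(z_a)(\rho_g\otimes 1)\xi',\xi'\big\rangle\,u_g.\]
Replacing $z_a$ by $\Psi(a)$ changes each side by less than $\varepsilon/2$.
In view of \eqref{coefficient}, this proves the proposition.
\end{proof}

\begin{theorem}\label{main}
Let $A$ be a weakly semiprojective $C^*$-algebra and let $B$ be a separable $C^*$-algebra with $B\prec A$, for example $B=A$.
Then exactly one of the following holds:
\begin{enumerate}
\item $B$ is nuclear,
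\item $C^*(\F_\infty)\prec B$.
\end{enumerate}
\end{theorem}

\begin{proof}
The two cases exclude each other since $C^*(\F_\infty)$ is not nuclear.
Assume that $B$ is not nuclear. We verify the criterion of Lemma \ref{criterion} for given $m$ and $\eta$.

Apply Proposition \ref{correlation} with $K=2/\eta$ to obtain $N$, $c$ and $n=mN$.
Put $\varepsilon=\eta c^2/4$ and take the corresponding $k$, $b_1,\dots,b_n$ and $\omega$.
Since $M_k(B)\prec A$, Proposition \ref{lifting} gives a finite quotient $G$ of $\F_n$ and a ccp map $\psi_0\colon M_k(B)\otimes C^*(G)\rightarrow C^*(\F_n)$ such that the contractions $x_i=b_i\otimes u_{\bar{g}_i}$ satisfy
\[\|\psi_0(x_i)-cu_i\|\leq 2\varepsilon,\qquad\|\psi_0(x_i^*x_j)\|\leq c^2+2\varepsilon,\qquad\|\psi_0(x_ix_j^*)\|\leq c^2+2\varepsilon\]
for all $i$ and all $j\neq i$.

Split $\{1,\dots,n\}$ into sets $I_1,\dots,I_m$ of size $N$.
Let $\psi$ be the composition of $\psi_0$ with the $^*$-homomorphism $C^*(\F_n)\rightarrow C^*(\F_m)$ which sends $u_i$ to $u_l$ for $i\in I_l$, and put
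\[z_l=\frac{1}{cN}\sum_{i\in I_l}x_i.\]
Then $\|\psi(z_l)-u_l\|\leq 2\varepsilon/c\leq\eta$ and
\[\|\psi(z_l^*z_l)\|\leq\frac{N+N^2(c^2+2\varepsilon)}{c^2N^2}=1+\frac{1}{c^2N}+\frac{2\varepsilon}{c^2}\leq 1+\eta.\]
The same bound holds for $\|\psi(z_lz_l^*)\|$.
Finally, $C^*(G)$ is the range of a conditional expectation on $M_{|G|}$, so $\psi$ extends to a ccp map on $M_{k|G|}(B)$.
Lemma \ref{criterion} now gives $C^*(\F_\infty)\prec B$.
\end{proof}

The second alternative is incompatible with the usual weakenings of nuclearity.
Recall that $B$ is {\itshape locally reflexive} if the inclusion of each finite-dimensional subspace of $B^{**}$ is a point-ultraweak limit of complete contractions into $B$.
By \cite{Kir93}, $B$ has the {\itshape weak expectation property} if and only if the minimal and maximal norms agree on its algebraic tensor product with $C^*(\F_\infty)$.
By \cite{Kir93} and the negative solution of Connes' embedding problem (\cite{JNVWY}), $C^*(\F_\infty)$ itself does not have this property.

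\begin{corollary}\label{exact}
Let $A$ be a weakly semiprojective $C^*$-algebra and let $B\prec A$ be separable.
For example, $B$ may be $A$ itself, a hereditary subalgebra of $A$, or the range of a conditional expectation on $A$.
Then the following are equivalent:
\begin{enumerate}
\item $B$ is nuclear,
\item $B$ is exact,
\item $B$ is locally reflexive,
\item $B$ has the weak expectation property.
\end{enumerate}
\end{corollary}

\begin{proof}
The implications (1)$\Rightarrow$(2)$\Rightarrow$(3) and (1)$\Rightarrow$(4) hold for all $C^*$-algebras (see \cite{BO08}).
By Theorem \ref{main} it remains to show that (3) and (4) fail if $C^*(\F_\infty)\prec B$.
Since ccp maps are contractive for both the minimal and the maximal tensor norm, (4) would pass from $B$ to $C^*(\F_\infty)$. So (4) fails.

To disprove (3), note that $s=\|\rho_{g_1}+\rho_{g_2}+\rho_{g_3}\|<3$ on $\ell^2(\F_3)$, because $g_1^{-1}g_2$ and $g_1^{-1}g_3$ generate a non-amenable group.
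Choose $\varepsilon\in(0,1)$ with $3(1-\varepsilon)^2>s$.
There are a matrix algebra $C$ over $B$, a ccp map $\psi\colon C\rightarrow C^*(\F_3)$ and contractions $b_i\in C$ with $\|\psi(b_i)-u_i\|<\varepsilon$.
Let $\varphi\colon C^{**}\rightarrow L(\F_3)$ be the normal extension of $\lambda\circ\psi$, and put
\[\Omega(x_1,x_2,x_3)=\sum_{i=1}^3\langle\varphi(x_i)\rho_{g_i}\delta_e,\delta_e\rangle\qquad(x_i\in C^{**}).\]
The functional $u_h\otimes u_g\mapsto\langle\lambda_h\rho_g\delta_e,\delta_e\rangle$ is a pointwise limit of the analogous functionals for finite quotients of $\F_3$, so it is a state on $C^*(\F_3)\otimes C^*(\F_3)$. Therefore
\begin{equation}\label{estimate}
|\Omega(x_1,x_2,x_3)|\leq\Big\|\sum_ix_i\otimes u_i\Big\|\tag{$\ast\ast$}
\end{equation}
for $x_i\in C$.
If $B$ were locally reflexive then so would be $C$, and \eqref{estimate} would hold for all $x_i\in C^{**}$.
We find elements violating it by means of the adjoint of $\varphi$ in the sense of \cite{AC82}.

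Let $p\in C^{**}$ be the support of the functional $f=\langle\varphi(\cdot)\delta_e,\delta_e\rangle$.
Since the trace of $L(\F_3)$ is faithful, $\varphi(x)=\varphi(pxp)$.
Represent $M=pC^{**}p$ on the GNS space of $f$, with cyclic and separating vector $\xi$ and modular objects $J$ and $\Delta$. Note that $\|\xi\|\leq 1$.
For positive $y\in\rho(\F_3)''$ the functional $\langle\varphi(\cdot)y\delta_e,\delta_e\rangle$ is positive and dominated by $\|y\|f$. So
\[\langle x\Lambda(y)\xi,\xi\rangle=\langle\varphi(x)y\delta_e,\delta_e\rangle\qquad(x\in M)\]
defines a unital map $\Lambda\colon\rho(\F_3)''\rightarrow M'$, which is completely positive because $\varphi$ is.
Put $y_i=\Lambda(\rho_{g_i})$ and $x_i=Jy_iJ\in M$.
Using the conjugate-linear automorphism of $C^*(\F_3)$ which fixes the $u_i$, and then Fell's absorption principle, we get
\[\Big\|\sum_ix_i\otimes u_i\Big\|=\Big\|\sum_iy_i\otimes u_i\Big\|\leq\Big\|\sum_i\rho_{g_i}\otimes u_i\Big\|=s.\]
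On the other hand, the contractions $a_i=pb_ip$ satisfy $\|\Delta^{1/4}a_i^*\xi\|^2=\langle Ja_i\xi,a_i^*\xi\rangle\leq 1$, so that
\[1-\varepsilon\leq|\langle\varphi(b_i)\rho_{g_i}\delta_e,\delta_e\rangle|=|\langle y_i\xi,a_i^*\xi\rangle|\leq\|\Delta^{-1/4}y_i\xi\|.\]
Since $\langle x_iy_i\xi,\xi\rangle=\langle y_i\xi,Jy_i^*\xi\rangle=\|\Delta^{-1/4}y_i\xi\|^2$, it follows that $\Omega(x_1,x_2,x_3)\geq 3(1-\varepsilon)^2>s$.
This contradicts \eqref{estimate}, so (3) fails.
\end{proof}

Tensor products of semiprojective $C^*$-algebras are sometimes semiprojective, as $\mathcal{O}_2\otimes\mathcal{O}_2\cong\mathcal{O}_2$ shows.
For this to happen, one of the factors has to be nuclear.

\begin{corollary}\label{tensor}
If $B_1$ and $B_2$ are separable non-nuclear $C^*$-algebras, then $B_1\otimes B_2$ is not weakly semiprojective.
\end{corollary}

\begin{proof}
Suppose that $A=B_1\otimes B_2$ is weakly semiprojective.
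Since $B_i\prec A$, Theorem \ref{main} gives $C^*(\F_n)\prec B_i$ for all $n$, and hence $C=C^*(\F_n)\otimes C^*(\F_n)\prec A$.
Let $\Gamma=\F_n\times\F_n$ and denote the canonical unitaries of $C$ by $w_g$, $g\in\Gamma$.
The $^*$-homomorphism $C\rightarrow L(\Gamma)$ and the vector $\delta_e$ define a regular coefficient with $\omega(w_g,g)=1$ for all $g$.

For every finite quotient $G$ of $\Gamma$, the assignment $w_g\mapsto w_g\otimes u_{\bar{g}}$ extends to a $^*$-homomorphism $C\rightarrow C\otimes C^*(G)$.
Indeed, if $G_1$ and $G_2$ are the images of the two factors, it is the tensor product of the analogous maps $C^*(\F_n)\rightarrow C^*(\F_n)\otimes C^*(G_i)$, followed by the multiplication $C^*(G_1)\otimes C^*(G_2)\rightarrow C^*(G)$.
Composing with the maps from Proposition \ref{lifting}, we obtain a net of ccp maps $C\rightarrow C^*(\Gamma)$ along which the image of each $w_g$ converges to $u_g$.
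So the minimal and maximal norms agree on the group ring of $\F_n\times\F_n$ for every $n$.
Then $C^*(\F_\infty)$ has the weak expectation property, a contradiction.
\end{proof}

We turn to the two problems mentioned in the introduction.
In the second part of the next statement, the new point is that exactness suffices. The nuclear case is a combination of \cite{End15} and \cite{TWW17}.

\begin{corollary}\label{simple}
Let $A$ be a separable simple $C^*$-algebra.
\begin{enumerate}
\item If $A$ is weakly semiprojective and embeds into $\prod_nD_n/\bigoplus_nD_n$ for some exact $C^*$-algebras $D_n$, then $A$ is nuclear.
\item Suppose that $A$ is unital and exact, satisfies the UCT, and either has a tracial state or is purely infinite.
Then $A$ is semiprojective if and only if it is a matrix algebra or a Kirchberg algebra with finitely generated $K$-theory.
\end{enumerate}
\end{corollary}

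\begin{proof}
In (1), some coordinate of a lift of the embedding is non-zero and hence injective.
So $A$ is exact and Corollary \ref{exact} applies.

For (2), recall that matrix algebras are semiprojective, and that a Kirchberg algebra satisfying the UCT is semiprojective if and only if its $K$-theory is finitely generated (\cite[Corollary 4.6]{End15}).
If $A$ is semiprojective then it is nuclear by Corollary \ref{exact}.
In the purely infinite case it is thus a Kirchberg algebra.
In the tracial case it is quasidiagonal, since this holds for every separable nuclear $C^*$-algebra with the UCT and a faithful trace (\cite{TWW17}).
Then $A$ embeds into some $\prod_nM_{k_n}/\bigoplus_nM_{k_n}$, and as in (1) it embeds into one of the $M_{k_n}$.
\end{proof}

Since nuclearity passes to inductive limits, Theorem \ref{main} and Corollary \ref{exact} also give

\begin{corollary}\label{limits}
If a non-nuclear $C^*$-algebra is the inductive limit of a sequence of weakly semiprojective $C^*$-algebras $A_n$, then $C^*(\F_\infty)\prec A_n$ for all but finitely many $n$.
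In particular, every inductive limit of exact semiprojective $C^*$-algebras is nuclear.
\end{corollary}

\begin{remark}
Because Corollary \ref{exact} applies to all separable $B\prec A$, it also excludes algebras which are not exact.
For example, no $C^*$-algebra with a conditional expectation onto a copy of $C^*_r(\F_2)$ is weakly semiprojective, and neither is any $C^*$-algebra with an exact non-nuclear ideal.
Some condition like $B\prec A$ is needed.
The dichotomy fails for arbitrary subalgebras, since $C^*_r(\F_2)$ embeds into $\mathcal{O}_2$.
It also fails for quotients, since $C^*_r(\F_2)$ is a quotient of $C^*(\F_2)$.
\end{remark}

\begin{remark}
The result of \cite{JNVWY} is used only for condition (4) of Corollary \ref{exact} and for Corollary \ref{tensor}.
Theorem \ref{main} and its consequences for exact and locally reflexive algebras are independent of it.
\end{remark}

\begin{remark}
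Corollary \ref{limits} restricts the building blocks in Blackadar's question but leaves the question itself open, since the relation $C^*(\F_\infty)\prec A_n$ need not survive in the limit.
We also do not know whether every simple semiprojective $C^*$-algebra is nuclear.
By Corollary \ref{simple}, a counterexample could not be embedded into $\ell^\infty(\mathcal{O}_2)/c_0(\mathcal{O}_2)$.
\end{remark}

\begin{thebibliography}{JNVWY}

\bibitem[AC82]{AC82} L. Accardi and C. Cecchini, \emph{Conditional expectations in von Neumann algebras and a theorem of Takesaki}, J. Funct. Anal. 45 (1982).

\bibitem[Bla85]{Bla85} B. Blackadar, \emph{Shape theory for $C^*$-algebras}, Math. Scand. 56 (1985).

\bibitem[Bla04]{Bla04} B. Blackadar, \emph{Semiprojectivity in simple $C^*$-algebras}, in: Operator algebras and applications, Adv. Stud. Pure Math. 38, 2004.

\bibitem[Bla16]{Bla16} B. Blackadar, \emph{The homotopy lifting theorem for semiprojective $C^*$-algebras}, Math. Scand. 118 (2016).

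\bibitem[BO08]{BO08} N. P. Brown and N. Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Grad. Stud. Math. 88, Amer. Math. Soc., 2008.

\bibitem[CS23]{CS23} J. R. Carri\'on and C. Schafhauser, \emph{An asymptotic homotopy lifting property}, arXiv:2311.06677.

\bibitem[Con76]{Con76} A. Connes, \emph{Classification of injective factors}, Ann. of Math. 104 (1976).

\bibitem[Dix77]{Dix77} J. Dixmier, \emph{$C^*$-algebras}, North-Holland, 1977.

\bibitem[ESS20]{ESS20} S. Eilers, T. Shulman and A. P. W. S{\o}rensen, \emph{$C^*$-stability of discrete groups}, Adv. Math. 373 (2020).

\bibitem[End14]{End14} D. Enders, \emph{Subalgebras of finite codimension in semiprojective $C^*$-algebras}, arXiv preprint, May 2014.

\bibitem[End15]{End15} D. Enders, \emph{Semiprojectivity for Kirchberg algebras}, arXiv:1507.06091.

\bibitem[End16]{End16} D. Enders, \emph{A characterization of semiprojectivity for subhomogeneous $C^*$-algebras}, Doc. Math. 21 (2016).

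\bibitem[GL09]{GL09} D. Gaboriau and R. Lyons, \emph{A measurable-group-theoretic solution to von Neumann's problem}, Invent. Math. 177 (2009).

\bibitem[Haa85]{Haa85} U. Haagerup, \emph{Injectivity and decomposition of completely bounded maps}, in: Operator algebras and their connections with topology and ergodic theory, Lecture Notes in Math. 1132, Springer, 1985.

\bibitem[HT05]{HT05} U. Haagerup and S. Thorbj{\o}rnsen, \emph{A new application of random matrices: $\operatorname{Ext}(C^*_{\mathrm{red}}(F_2))$ is not a group}, Ann. of Math. 162 (2005).

\bibitem[JNVWY]{JNVWY} Z. Ji, A. Natarajan, T. Vidick, J. Wright and H. Yuen, \emph{$\mathrm{MIP}^*=\mathrm{RE}$}, arXiv:2001.04383.

\bibitem[Kir93]{Kir93} E. Kirchberg, \emph{On non-semisplit extensions, tensor products and exactness of group $C^*$-algebras}, Invent. Math. 112 (1993).

\bibitem[Lor97]{Lor97} T. A. Loring, \emph{Lifting solutions to perturbing problems in $C^*$-algebras}, Fields Inst. Monogr. 8, Amer. Math. Soc., 1997.

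\bibitem[PS86]{PS86} T. Pytlik and R. Szwarc, \emph{An analytic family of uniformly bounded representations of free groups}, Acta Math. 157 (1986).

\bibitem[Shu25]{Shu25} T. Shulman, \emph{Homotopy lifting, asymptotic homomorphisms, and traces}, arXiv:2508.00125.

\bibitem[ST12]{ST12} A. P. W. S{\o}rensen and H. Thiel, \emph{A characterization of semiprojectivity for commutative $C^*$-algebras}, Proc. Lond. Math. Soc. 105 (2012).

\bibitem[Tak73]{Tak73} M. Takesaki, \emph{Duality for crossed products and the structure of von Neumann algebras of type III}, Acta Math. 131 (1973).

\bibitem[TWW17]{TWW17} A. Tikuisis, S. White and W. Winter, \emph{Quasidiagonality of nuclear $C^*$-algebras}, Ann. of Math. 185 (2017).

\bibitem[Was76]{Was76} S. Wassermann, \emph{On tensor products of certain group $C^*$-algebras}, J. Funct. Anal. 23 (1976).

\end{thebibliography}

\end{document}
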